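# Deligne's existence conjecture for skeleton sheaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth variety over a finite field. Deligne asked whether every compatible system of lisse $\ell$-adic sheaves on the curves in $X$, with ramification bounded by a divisor at infinity, comes from a lisse sheaf on $X$. This was known for potentially tame systems and in rank one. We prove it in all ranks, under a weaker hypothesis on the ramification, and deduce the analogue for overconvergent $F$-isocrystals.

## 1. Introduction

Let $X$ be a smooth connected separated scheme of finite type over $\mathbb F_q$, of characteristic $p$, and let $\ell$ be a prime. A *coefficient object* is a lisse Weil $\overline{\mathbb Q}_\ell$-sheaf if $\ell\ne p$, and an overconvergent $F$-isocrystal with $\overline{\mathbb Q}_p$-coefficients if $\ell=p$.

A *skeleton sheaf* $V$ of rank $r$ assigns a polynomial $f_x(T)$ of degree $r$ to each $x\in X(k)$, for each finite $k/\mathbb F_q$, subject to one condition. For every morphism $\varphi:C\to X$ from a smooth connected curve, there must be a coefficient object $V_C$ on $C$ with
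$$\det(1-T\,\mathrm{Fr}_c\mid V_C)=f_{\varphi(c)}(T)\qquad\text{for all } k \text{ and all } c\in C(k).$$
For $\ell\ne p$ these are the 2-skeleton sheaves of Esnault and Kerz [EK, §2.2].

Let $\overline X$ be a normal compactification of $X$, and $D$ an effective Cartier divisor supported on $\overline X\setminus X$. The ramification of $V$ is *bounded by $D$* if, on the completed normalization of every integral curve in $X$, the Swan divisor of $V$ is at most the pullback of $D$. For $\ell=p$, read "irregularity" for "Swan conductor" throughout.

For $\ell\ne p$, Deligne asked whether every such $V$ comes from a lisse sheaf on $X$ [EK, Questions 1.2 and 2.3]. The positive answer is known as the existence conjecture of Deligne, or of Deligne and Drinfeld [KS, BKS].

### Previous results

* Drinfeld [Dr], using a method of Wiesend [Wi], proved the conjecture for $D=0$. More generally, he proved it when one dominant étale morphism $X'\to X$ makes $V$ tame on all curves.
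* Kerz and Saito [KS] proved it in rank one for $p\ne2$. Binda, Krishna and Saito [BKS] proved the rank one case for all $p$.
* Deligne proved that there are finitely many irreducible skeleton sheaves of given rank and bounded ramification, up to twist [EK, Theorem 2.4].

To my knowledge, the conjecture was open for wild ramification in every rank $r\ge2$, already for surfaces.

### New results

**Theorem A.** *Every skeleton sheaf on $X$ with ramification bounded by a divisor $D$ comes from a coefficient object on $X$. In particular, the map $\mathcal R_r(X,D)\to\mathcal V_r(X,D)$ of [EK, Question 2.3] is bijective for all $r$ and $D$.*

We prove more. For an integral curve $Z\subset X_{\overline{\mathbb F}_q}$, let $\mathrm{Sw}(V,Z)$ be the sum of the Swan conductors of $V$ at the points of the completed normalization of $Z$.

**Theorem B.** *Let $n=\dim X\ge2$, and let $U\subset X$ be a dense affine open subset with a closed embedding in an affine space. Let $Z$ range over the closed integral curves in $U_{\overline{\mathbb F}_q}$. For a skeleton sheaf $V$ on $X$, the following are equivalent.*

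1. *$V$ comes from a coefficient object on $X$.*
2. *$\mathrm{Sw}(V,Z)=O(\deg Z)$.*
3. *$\mathrm{Sw}(V,Z)\le\kappa(\deg Z)$ for some function $\kappa(\delta)=o(\delta^{n/(n-1)})$.*

For $\ell\neq p$ the proofs use only published results. The case $\ell=p$ also uses Kedlaya's preprint [Ke2].

### Method

Our method has a parallel in Abe's paper [Ab1]. Abe works with objects that have Frobenius polynomials but are not Galois representations. He recognizes them by testing against known global objects, through a converse theorem. He replaces the Galois-theoretic Čebotarev argument by weights and archimedean equidistribution [Ab1, §§3, 5].

A skeleton sheaf poses the same difficulty, and we too use weights and equidistribution. We prove a converse theorem (Theorem 3.3): a function that is Galois-theoretic on all curves, and is not negligible, correlates with a global Galois cover. In place of the product formula used by Abe, it rests on weights and a dimension count.

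The count is as follows. A complete intersection of $n-1$ hypersurfaces of degree $e$ can pass through about $e^n/n!$ general points. Its covers with bounded ramification have only $O(e^{n-1})$ moduli. In a high moment, the first number outweighs the second. A density increment argument then produces the étale cover required by Drinfeld's theorem.

The use of quasi-orthogonality in an inverse theorem is in the spirit of [FKM]. Averaging over random lines is borrowed from low-degree testing [RS].

### Quoted results

Besides Weil II [De1] and standard algebraic geometry, we use the following.

**(I)** [Dr, Theorem 2.5 and Remark 2.6(iii)] Let $\ell\ne p$, and let $V$ be a skeleton sheaf whose $V_C$ are étale sheaves. Suppose there is a dominant étale $X'\to X$ such that $V_C$ is tame for every curve $C\to X'$. Then $V$ comes from a lisse sheaf.

**(II)** [Dr, Theorem 2.15] Given finitely many closed points of $X$, there is a smooth connected curve $C\to X$ on which each of them lifts to a point with the same residue field.

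**(III)** [De2, Proposition 2.5], [EK, Theorem 5.1] Let $\ell\neq p$ and $B\ge2$. Consider two semisimple lisse sheaves of rank $r$ on a smooth geometrically connected affine curve over $\mathbb F_q$. Suppose the genus, the number of geometric points at infinity and the total Swan conductors are at most $B$. If the Frobenius polynomials agree at the closed points of degree at most $c(r,q)\log B$, then the sheaves are isomorphic.

**(IV)** Let $\sigma:\overline{\mathbb Q}_\ell\to\overline{\mathbb Q}_{\ell'}$ be a field isomorphism. Every coefficient object on $X$ has a *companion*, with Frobenius polynomials $\sigma(f_x)$. One reduces by twisting to irreducible objects of finite determinant ([De1, 1.3.4], [Ab1, Lemma 6.1]). The result is then due to Lafforgue [La] and Abe [Ab2] for curves. In higher dimension it is in [De2, Dr] for $\ell,\ell'\ne p$, in [AE, Ke1] for $\ell=p\neq\ell'$, and in [Ke2] for $\ell'=p$.

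## 2. Preliminaries

Fix $n\ge2$ and put $s=n/(n-1)$. Fix a nondecreasing function $\kappa$ with $\kappa(\delta)\ge\delta$ and $\kappa(\delta)=o(\delta^s)$.

Let $k$ be a finite field of characteristic $p$ with $Q$ elements, and $k_j$ its extension of degree $j$. Implied constants, and the words "bounded" and "large", may depend on $p,n,\kappa$ and on the numerical parameters of the statement at hand. **They never depend on $k$.** We write $\mathbb E$ for the average over a finite set, and take all $L^a$ norms with respect to it.

### 2.1 Conductors

Let $C$ be a smooth geometrically connected curve over $k$, with completion $\overline C$. Let $\rho$ be an $\ell$-adic representation ($\ell\ne p$) or a finite quotient of $\pi_1(C)$. For $v\in\overline C(\bar k)$, let $\beta_v(\rho)\geq0$ be the largest upper ramification break; it is $0$ if $\rho$ is tame at $v$. Put
$$\operatorname{cond}(\rho)=\sum_{v\in(\overline C\setminus C)(\bar k)}(1+\beta_v(\rho)).$$
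For a representation, $\beta_v\le \mathrm{Sw}_v\le(\dim\rho)\beta_v$. The discriminant exponent $\delta_v$ of a separable cover of degree $d$ is the Artin conductor of its permutation representation. Hence
$$\beta_v\le\delta_v\le d(1+\beta_v).\tag{2.1}$$

### 2.2 Equidistribution

Let $\deg:\pi_1(C)\to\widehat{\mathbb Z}$ send Frobenius elements of $k$-points to $1$. For a finite quotient $\rho:\pi_1(C)\to G$, let $G^0$ and $G^1$ be the images of the elements of degree $0$ and $1$. For a class function $\phi$ on $G$ with $|\phi|\le1$, Čebotarev's theorem gives
$$Q^{-1}\sum_{x\in C(k)}\phi(\rho(\mathrm{Fr}_x))=\mathbb E_{g\in G^1}\phi(g)+O(Q^{-1/2}).\tag{2.2}$$

Identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. Let $\mathcal F,\mathcal G$ be geometrically irreducible lisse sheaves, pure of weight $0$, with trace functions $t_{\mathcal F},t_{\mathcal G}$. By Weil II and the Grothendieck–Ogg–Shafarevich formula,
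$$Q^{-1}\sum_{x\in C(k)}t_{\mathcal F}(x)\overline{t_{\mathcal G}(x)}=\begin{cases}1+O(Q^{-1/2})&\text{if }\mathcal F=\mathcal G,\\ O(Q^{-1/2})&\text{if }\mathcal F\not\cong\mathcal G\text{ geometrically.}\end{cases}\tag{2.3}$$
The constants in (2.2) and (2.3) depend only on the genus, the conductors, and $|G|$ or the ranks.

By Clifford theory, an irreducible sheaf that is not geometrically irreducible has trace zero on $C(k)$. Two geometrically irreducible sheaves that are geometrically isomorphic have proportional trace functions.

### 2.3 Twisted covers

For $g\in G^1$, let $\pi_1(C)$ act on the set $G^0$ by $\gamma\cdot h=\rho(\gamma)hg^{-\deg\gamma}$. This defines a geometrically connected finite étale cover $Y_g\to C$ of degree $|G^0|$. By (2.1), its discriminant has degree at most $|G|\operatorname{cond}(\rho)$.

The number of points of $Y_g(k_j)$ above $x\in C(k_j)$ is
$$\#\{h\in G^0: h^{-1}\rho(\mathrm{Fr}_x)h=g^j\}.\tag{2.4}$$
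Write $\nu_g(x)$ for this number when $j=1$. For every class function $\phi$,
$$\phi(\rho(\mathrm{Fr}_x))=\mathbb E_{g\in G^1}\,\phi(g)\nu_g(x)\qquad(x\in C(k)).\tag{2.5}$$
The construction of $Y_g$ and formula (2.4) apply to smooth geometrically connected varieties of any dimension.

### 2.4 Primitive elements

Let $Y\to\overline C$ be a separable cover of degree $d$, with $Y$ smooth, projective and geometrically connected. Let $E$ be an effective divisor on $Y$ of degree greater than $2g_Y$. If $Q\ge2^{d+1}$, then at least half of the elements of $H^0(Y,\mathcal O(E))$ generate $k(Y)$ over $k(C)$.

Indeed, there are at most $2^d$ proper intermediate fields. Since $E$ is very ample, each meets $H^0(Y,\mathcal O(E))$ in a proper subspace.

### 2.5 Lines

A *line* is a pair $L=(a,b)\in k^n\times k^n$. If $b\neq0$, we also write $L$ for the curve $\tau\mapsto a+\tau b$. For a function $f$ on $k^n$, put
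$$\Lambda f(L)=\mathbb E_{\tau\in k}f(a+\tau b).$$
Then $\mathbb E\Lambda f=\mathbb Ef$, and $\Lambda$ does not increase any $L^a$ norm with $a\geq 1$.

For random $L$, the points $a+\tau b$ are uniform and pairwise independent. Hence
$$\|\Lambda f-\mathbb Ef\|_2\le Q^{-1/2}\|f\|_2.\tag{2.6}$$
The operator $\Lambda-\mathbb E$ has norm at most $2$ on $L^1$ and on $L^\infty$. Riesz–Thorin interpolation gives
$$\|\Lambda f-\mathbb Ef\|_s\le2Q^{-1/n}\|f\|_s,\qquad \|\Lambda f-\mathbb Ef\|_n\le2Q^{-1/n}\|f\|_n.\tag{2.7}$$

## 3. The converse theorem

### Covers and atoms

A *cover of complexity $\le M$* is a polynomial $P\in k[x_1,\dots,x_n,T]$ of total degree at most $M$, monic and nonconstant in $T$, with nonzero discriminant $\Delta_P(x)$. Put $U_P=\{\Delta_P\ne0\}\subset\mathbb A^n_k$. The action on the roots gives a finite quotient $\rho_P:\pi_1(U_P)\to\Gamma_P$.

The *atoms* of $P$ are the nonempty fibres of the map that sends $x\in U_P(k)$ to the conjugacy class of $\rho_P(\mathrm{Fr}_x)$. We say that they have complexity $\le M$. There are $O(1)$ of them, and they cover all but $O(Q^{n-1})$ points of $k^n$.

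The least common multiple $P''$ of two covers $P,P'$ is a cover, of complexity at most the sum of theirs. Each atom of $P''$ lies in an atom of $P$ and in an atom of $P'$.

Call a line $L=(a,b)$ *$P$-good* if $b\ne0$, $L$ meets $U_P$, and the geometric fundamental group of $L\cap U_P$ maps onto $\Gamma_P^0$. In that case $\pi_1(L\cap U_P)$ maps onto $\Gamma_P$.

**Lemma 3.1.** *Let $P$ have complexity $\le M$.*

*(a) Let $Z\subset\mathbb A^n_k$ be a closed geometrically integral curve meeting $U_P$. On the normalization of $Z\cap U_P$ we have $\operatorname{cond}(\rho_P)\ll\deg Z$.*

*(b) The proportion of lines that are not $P$-good is $O(Q^{-1})$.*

*Proof.* Let $d=\deg_TP$.

(a) At a geometric place $v$ of $Z$, put $h_v=\max(0,-\operatorname{ord}_vx_1,\dots,-\operatorname{ord}_vx_n)$. Then $\sum_v h_v=\deg Z$. So $\Delta_P$ has $O(\deg Z)$ poles and zeros, and there are $O(\deg Z)$ boundary points.

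If $z$ is a uniformizer at $v$, the roots of $P$ become integral after multiplication by $z^{Mh_v}$. Thus $\delta_v\le\operatorname{ord}_v\Delta_P+d(d-1)Mh_v$. Summing over all $v$ gives $\sum\delta_v\le M^3\deg Z$. Now apply (2.1).

(b) The covers with given $M$ and $d$ are parametrized by a scheme $S$ of finite type over $\mathbb F_p$. Consider the $S_d$-torsor of orderings of the roots. A line with $b\ne0$ is good exactly when this torsor has as many geometric connected components over $L\cap U_P$ as over $U_P$. This is a constructible condition on $S\times\mathbb A^{2n}$ (EGA IV, 9.7.9).

By Bertini's theorem [Jo, 6.3 and 6.7], the preimage of a general line under a dominant map from a geometrically irreducible variety to $\mathbb A^n$ is geometrically irreducible. So the fibres over $S$ of the bad locus have dimension less than $2n$. Hence they have $O(Q^{2n-1})$ points, uniformly. ∎

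### Frobenian functions

A function $u:k^n\to[-1,1]$ is *$M$-Frobenian* if the following holds for every smooth geometrically connected closed curve $C\subset\mathbb A^n_k$. There are a dense open $C^\circ\subset C$, a finite quotient $\rho:\pi_1(C^\circ)\to G$ and a class function $\phi:G\to[-1,1]$ such that
$$|G|\le M,\qquad\operatorname{cond}(\rho)\le M\kappa(\deg C),\qquad u(x)=\phi(\rho(\mathrm{Fr}_x))\ \text{ on }C^\circ(k).$$
No compatibility is required between the groups attached to different curves.

A product of two $M$-Frobenian functions is $O(1)$-Frobenian. By Lemma 3.1(a), so is the indicator of an atom of complexity $\le M$.

### Counting functions

A *counting function of complexity $\le M$* on $k^m$ is a linear combination, with arbitrary real coefficients, of at most $M$ functions of the form
$$x\mapsto\#\{y\in k^M:g_1(x,y)=\dots=g_M(x,y)=0\},$$
where the $g_i$ are polynomials over $k$ of degree at most $M$.

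In a bounded number of variables, bounded complexity is preserved by:

* products and linear combinations of boundedly many functions;
* substitution of polynomials of bounded degree, including constants, for variables;
* summation over some of the variables.

The indicator of a point has bounded complexity. So does the indicator of the $k$-points of a fixed constructible subset of $\mathbb A^m_{\mathbb F_p}$.

**Lemma 3.2.** *If $u$ is $M$-Frobenian and $(a,b)$ is a line, then $\tau\mapsto u(a+\tau b)$ is a counting function of bounded complexity.*

*Proof.* We may assume that $b\ne0$ and $Q$ is large, and we may change $O(1)$ values. By (2.5) it suffices to treat each $\nu_g$.

The completion of $Y_g$ has bounded genus and bounded degree over $\mathbb P^1$. By §2.4 it has a primitive element with poles only above $\infty$, of bounded order. The minimal polynomial $P(\tau,T)$ of this element has bounded degree. Outside $O(1)$ points, $\nu_g(\tau)=\#\{y\in k:P(\tau,y)=0\}$. ∎

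Call $u$ *$M'$-uniform* if $|\mathbb E(u1_A)|\le Q^{-1/(2n)}$ for every atom $A$ of complexity $\le M'$.

**Theorem 3.3 (converse theorem).** *For every $M$ there is an $M'$ with the following property. Let $\varepsilon>0$, and let $Q$ be large in terms of $M$ and $\varepsilon$. Then every $M$-Frobenian, $M'$-uniform function $u$ on $k^n$ satisfies $\|u\|_2<\varepsilon$.*

The next two sections prove this by bounding one correlation from above and from below.

## 4. The upper bound

**Lemma 4.1.** *For every $M$ there is an $M'$ with the following property. If $u$ is $M$-Frobenian and $M'$-uniform, and $\Psi$ is a counting function on $k^n$ of complexity $\le M$, then*
$$|\mathbb E(\Psi u)|\ll Q^{-1/(2n)}\|\Psi\|_s.$$

*Proof.* We may assume that $Q$ is large. In this proof $\ell$ is a fixed odd prime different from $p$.

*Step 1: a cover attached to $\Psi$.* Let $S$ be the affine space over $\mathbb F_p$ that parametrizes the $M$ systems of equations in the definition of $\Psi$. Let $f:\mathcal Y\to\mathbb A^n\times S$ be the disjoint union of the $M$ universal schemes, and put $\mathcal L=\bigoplus_jR^jf_!\mathbb Q_\ell$. This sheaf is constructible and mixed [De1, 3.3.1]. By the trace formula, $\Psi$ is a linear combination of trace functions of direct summands of $\mathcal L_\sigma$, for some $\sigma\in S(k)$.

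We claim that there is a cover $P$ of bounded complexity with two properties: $\mathcal L_\sigma$ is lisse on $U_P$, and $\ker\rho_P$ acts on it by matrices congruent to $1$ modulo $\ell$.

By noetherian induction, it suffices to prove this for $\sigma$ in a dense open subset of each integral closed $S'\subset S$. On some nonempty open set $\{h\ne0\}\subset\mathbb A^n\times S'$, the sheaf $\mathcal L$ is lisse and has a lattice. After shrinking this set, the reduction of the lattice modulo $\ell$ is trivialized by a finite étale cover $\{P_0=0\}$, with $P_0\in\mathcal O(S')[x][T]$ monic. Whenever $h_\sigma\ne0$, take for $P$ the least common multiple of $P_{0,\sigma}$ and $T(T-h_\sigma)$. This proves the claim. Let $M'$ bound the complexity of $P$.

*Step 2: decomposition on a good line.* Let $L$ be $P$-good and put $L^\circ=L\cap U_P$. The irreducible constituents of $\mathcal L_\sigma|_{L^\circ}\otimes\overline{\mathbb Q}_\ell$ are pure [De1, 3.4.1]. By §2.2, on $L^\circ(k)$ we can write
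$$\Psi=\sum_ic_it_i$$
with boundedly many terms. Here $t_i$ is the trace function of a constant twist $\mathcal F_i$ of a constituent. The $\mathcal F_i$ are pure of weight $0$, geometrically irreducible, and pairwise geometrically nonisomorphic.

Their ranks are bounded, so $|t_i|\ll1$. The group $\ker\rho_P$ acts on $\mathcal L_\sigma$ through a pro-$\ell$ group, and wild inertia is pro-$p$. So $\operatorname{cond}(\mathcal F_i)\le\operatorname{cond}(\rho_P|_{L^\circ})\ll1$.

By (2.3),
$$c_i=Q^{-1}\sum_{x\in L^\circ(k)}\Psi(x)\overline{t_i(x)}+O\big(Q^{-1/2}\max_j|c_j|\big).$$
Since $Q$ is large, it follows that
$$\max_i|c_i|\ll(\Lambda|\Psi|)(L).\tag{4.1}$$

*Step 3: the correlation of $t_i$ with $u$.* Suppose first that $\mathcal F_i$ has infinite geometric monodromy. Outside $O(1)$ points, $u|_L$ is a combination, with bounded coefficients, of boundedly many trace functions with finite monodromy and bounded conductor. So (2.3) gives $Q^{-1}\sum_{L^\circ(k)} t_iu\ll Q^{-1/2}$.

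Suppose instead that $\mathcal F_i$ has finite geometric monodromy. A degree zero element of $\pi_1(L^\circ)$ killed by $\rho_P$ acts on $\mathcal F_i$ with finite order, and with eigenvalues congruent to $1$ modulo $\ell$. Since $\ell$ is odd, it acts trivially.

Now let $x,y\in L^\circ(k)$ lie in the same atom. As $L$ is good, we can choose their Frobenius elements in $\pi_1(L^\circ)$ with the same image in $\Gamma_P$. They then differ by an element of the kind just considered, so $t_i(x)=t_i(y)$. Thus $t_i$ is constant on the intersection of $L$ with each atom.

Combining the two cases with (4.1), we get, for every line $L$,
$$|\Lambda(\Psi u1_{U_P})(L)|\ll(\Lambda|\Psi|)(L)\cdot\Big(Q^{-1/2}+1_{L\text{ not good}}+\sum_{A\text{ atom of }P}|\Lambda(u1_A)(L)|\Big).$$
For lines that are not good this is trivial.

*Step 4: averaging.* By Lemma 3.1(b), (2.7) and uniformity, the bracket has $L^n$ norm $\ll Q^{-1/(2n)}$. Hölder's inequality gives the required bound for $\mathbb E(\Psi u1_{U_P})$. By Hölder again, the complement of $U_P$ contributes $O(Q^{-1/n}\|\Psi\|_s)$. ∎

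The saving can be repeated in each of several variables, because $u$ is itself a counting function on lines. Write $u^{\otimes N}(x_1,\dots,x_N)=\prod_i u(x_i)$, where now each $x_i$ is a point of $k^n$.

**Proposition 4.2.** *For all $M,N$ there is an $M'$ with the following property. If $u$ is $M$-Frobenian and $M'$-uniform, and $\Phi$ is a counting function on $(k^n)^N$ of complexity $\le M$, then*
$$|\mathbb E(\Phi\,u^{\otimes N})|\ll Q^{-N/(2n)}\|\Phi\|_s.$$

*Proof.* For $0\le j\le N$ and lines $L_i=(a_i,b_i)$, define $\Phi_j(L_1,\dots,L_j,x_{j+1},\dots,x_N)$ to be
$$\mathbb E_{\tau_1,\dots,\tau_j}\ \Phi(a_1+\tau_1b_1,\dots,a_j+\tau_jb_j,x_{j+1},\dots,x_N)\prod_{i\le j}u(a_i+\tau_ib_i).$$
Then $\Phi_0=\Phi$ and $\mathbb E\Phi_N=\mathbb E(\Phi u^{\otimes N})$.

Fix all arguments of $\Phi_j$ except $x_{j+1}$, and call the resulting function $\Psi$. By Lemma 3.2, it is a counting function whose complexity is bounded in terms of $M$ and $N$. The corresponding slice of $\Phi_{j+1}$ is $\Lambda(\Psi u)$. For suitable $M'$, Lemma 4.1 and (2.7) give
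$$\|\Lambda(\Psi u)\|_s\le|\mathbb E(\Psi u)|+2Q^{-1/n}\|\Psi\|_s\ll Q^{-1/(2n)}\|\Psi\|_s.$$
Raise this to the power $s$ and average over the fixed arguments. We obtain $\|\Phi_{j+1}\|_s\ll Q^{-1/(2n)}\|\Phi_j\|_s$. Iterating proves the proposition. ∎

## 5. The lower bound

### Counting covers of a curve

**Lemma 5.1.** *Let $\overline C$ be a smooth projective geometrically connected curve of genus $g$ over $k$. Up to isomorphism, it has $O_{g,d,R}(Q^{2R})$ connected separable covers of degree $d$ whose discriminant has degree at most $R$.*

*Proof.* There are $O(Q^R)$ possible discriminant divisors $\sum\delta_vv$, where $v$ now runs over closed points.

Let $K$ be a local field with $Q_K$ residue classes. Serre's mass formula [Se] states that $\sum_{K'}Q_K^{-(\delta(K')-m+1)}=m$. Here $K'\subset K^{\rm sep}$ runs over the totally ramified extensions of degree $m$, and $\delta(K')$ is the discriminant exponent. So at most $mQ_K^\delta$ of them have exponent $\delta$.

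Apply this over the unramified extensions of the completion of $k(\overline C)$ at $v$. It follows that this completion has $O(Q^{\delta_v\deg v})$ étale algebras of degree $d$ and exponent $\delta_v$. So there are $O(Q^{2R})$ choices for the discriminant together with the local algebras along its support.

Fix one choice, realized by a cover $Y_0$, and let $Z$ be the Galois closure of $Y_0$. By (2.1) and Riemann–Hurwitz, the genus $g_Z$ of $Z$ over its constant field is bounded. For any other cover $Y$ with the same data, a compositum $k(Y)k(Z)$ is everywhere unramified over $k(Z)$, of degree at most $d$.

The group $\pi_1(Z)$ is topologically generated by $2g_Z+1$ elements (SGA 1, X.2.6). So there are $O(1)$ such composita, and each has $O(1)$ subfields containing $k(\overline C)$. ∎

### Random curves and random covers

Fix $e\ge2$. Let $\mathcal P$ be the space of polynomials over $k$ of degree at most $e$ in $n$ variables. For $F\in\mathcal P^{n-1}$, let $C_F\subset\mathbb A^n$ be its zero scheme.

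Call $F$ *smooth* if the degree $e$ homogenizations of its entries cut out a smooth curve $\overline C_F\subset\mathbb P^n$. By Bertini's theorem, all but a proportion $O(Q^{-1})$ of the $F$ are smooth. For these, $\overline C_F$ is geometrically connected, projectively normal, of degree $e^{n-1}$, and contained in no hyperplane. Its homogeneous ideal is generated by its equations. Its Hilbert function and its genus $g_0$ depend only on $n$ and $e$.

A polynomial $P\in k[x][T]$, monic in $T$, *defines* a cover $Y\to\overline C_F$ if $k(Y)\cong k(C_F)[T]/(P)$ over $k(C_F)$.

**Lemma 5.2.** *Fix $e,d,R$, and let $Q$ be large. There are a bounded integer $m$ and a counting function $\omega(F,P)\ge0$ of bounded complexity, whose variables are the coefficients of $F\in\mathcal P^{n-1}$ and of*
$$P=T^d+a_1T^{d-1}+\dots+a_d,\qquad a_i\in k[x],\quad\deg a_i\le im,$$
*with the following properties.*

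*(a) $\omega(F,P)=0$ unless $F$ is smooth, and $\sum_P\omega(F,P)\ll1$.*

*(b) Let $F$ be smooth. Let $Y\to\overline C_F$ be a geometrically connected separable cover of degree $d$, with discriminant of degree at most $R$. Then $\sum_{P\text{ defining }Y}\omega(F,P)\gg Q^{-3R}$.*

*Proof.* For $Y$ as in (b), we have $g_Y-1=d(g_0-1)+R_Y/2$, where $R_Y\in[0,R]$ is the degree of the discriminant. Choose $m$ with $dme^{n-1}>2g_Y$ for all such $Y$. Let $\mathcal H_Y$ be the space of functions on $Y$ with poles bounded by $m$ times the pullback of the hyperplane at infinity. By Riemann–Roch,
$$\dim\mathcal H_Y=a-R_Y/2,\qquad\text{where } a=dme^{n-1}-d(g_0-1).$$

Let $H$ be the set of pairs $(F,P)$ such that $F$ is smooth and $P$ defines a cover as in (b). Equivalently:

* $F$ is smooth;
* the discriminant of $P$ is not identically zero on $C_F$;
* the curve $\{F=P=0\}$ is geometrically integral, of geometric genus at most $1+d(g_0-1)+R/2$.

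These conditions define a constructible set over $\mathbb F_p$. For the genus this follows by noetherian induction: after a finite extension of the function field of an integral base, the generic curve is birational to a smooth projective curve, and this birational equivalence spreads out. So $1_H$ is a counting function of bounded complexity.

Fix a smooth $F$. If $P$ defines $Y$, the degree bounds on the $a_i$ show that the class of $T$ lies in $\mathcal H_Y$.

Conversely, let $\theta\in\mathcal H_Y$ be a primitive element. The $i$-th coefficient of its minimal polynomial is a section of $\mathcal O(im)$ on $\overline C_F$. By projective normality, this minimal polynomial lifts to exactly $Q^b$ polynomials $P$ of the given shape, where $b$ depends only on $n,e,d,m$.

By Lemma 5.1, the number of $P$ with $(F,P)\in H$ is therefore $\ll Q^{2R+a+b}$. On the other hand, at most $d$ elements $\theta$ share a minimal polynomial. So by §2.4, each $Y$ is defined by at least $Q^{a-R/2+b}/(2d)$ polynomials $P$. Take $\omega=Q^{-2R-a-b}1_H$. ∎

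**Lemma 5.3.** *Let $N\le\dim\mathcal P-n+1$. For $\mathbf x=(x_1,\dots,x_N)\in(k^n)^N$, put*
$$\mu(\mathbf x)=Q^{(n-1)N}\,\operatorname{Prob}_F\big(F\text{ is smooth and }x_1,\dots,x_N\in C_F\big).$$
*Then $\|\mu\|_s\ll1$.*

*Proof.* Let $\operatorname{rk}\mathbf x$ be the rank of the evaluation map $\mathcal P\to k^N$. Then $\mu(\mathbf x)\le Q^{(n-1)(N-\operatorname{rk}\mathbf x)}$. Since $s-1=1/(n-1)$,
$$\|\mu\|_s^s\le\mathbb E_{\mathbf x}\,\mu(\mathbf x)Q^{N-\operatorname{rk}\mathbf x}=\mathbb E_F\,1_{F\text{ smooth}}\sum_{\mathbf x\in C_F(k)^N}Q^{-\operatorname{rk}\mathbf x}.$$

Fix a smooth $F$ and points $x_1,\dots,x_j\in C_F(k)$ with $j<N$. The elements of $\mathcal P$ that vanish at these points form a space of dimension at least $n$. Those that vanish on all of $C_F$ form a space of dimension $n-1$.

So some element vanishes at $x_1,\dots,x_j$ but not on $C_F$. By Bézout's theorem, at most $e^n$ choices of $x_{j+1}\in C_F(k)$ fail to increase the rank. There are $O(Q)$ other choices, and each contributes a factor $Q^{-1}$. By induction on $j$, the inner sum is $O(1)$. ∎

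### Proof of Theorem 3.3

Put $R=M^2\kappa(e^{n-1})$, and let $N$ be the largest even integer not exceeding $\binom{n+e}{n}-n+1$. As $e\to\infty$, we have $R=o(e^n)$ and $N\sim e^n/n!$. Fix $e$ so large that
$$N/(2n)>3R.\tag{5.1}$$

For $1\le d\le M$, let $\omega_d$ be given by Lemma 5.2. Put $\nu_P(x)=\#\{y\in k:P(x,y)=0\}$, and define
$$\Phi(\mathbf x)=Q^{(n-1)N}\,\mathbb E_F\sum_{d\le M}\sum_P\omega_d(F,P)\prod_{i=1}^N1_{C_F}(x_i)\,\nu_P(x_i).$$
This is a counting function of complexity bounded in terms of $M$. By Lemma 5.2(a), $0\le\Phi\ll\mu$, so $\|\Phi\|_s\ll1$ by Lemma 5.3.

Proposition 4.2 now provides an $M'$, independent of $\varepsilon$, such that
$$|\mathbb E(\Phi u^{\otimes N})|\ll Q^{-N/(2n)}\tag{5.2}$$
for every $M$-Frobenian, $M'$-uniform $u$.

On the other hand,
$$\mathbb E(\Phi u^{\otimes N})=\mathbb E_F\sum_{d,P}\omega_d(F,P)\Big(Q^{-1}\sum_{x\in C_F(k)}\nu_P(x)u(x)\Big)^N.\tag{5.3}$$
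Every term is nonnegative, because $N$ is even.

Suppose that $\|u\|_2\ge\varepsilon$. The events $x\in C_F$, for $x\in k^n$, have probability $Q^{1-n}$ and are pairwise independent. So $Q^{-1}\sum_{C_F(k)}u^2$ has mean $\|u\|_2^2$ and variance at most $Q^{-1}$. For large $Q$, at least half of all $F$ are therefore smooth and satisfy
$$Q^{-1}\sum_{C_F(k)}u^2\ge\varepsilon^2/2.$$

Take such an $F$, and expand one factor $u$ by (2.5). We find a twisted cover $Y_g$ with
$$\Big|Q^{-1}\sum_{C_F^\circ(k)}\nu_gu\Big|\ge\varepsilon^2/3.$$
Its degree is at most $M$, and its discriminant has degree at most $R$.

If $P$ in (5.3) defines this cover, then $\nu_P=\nu_g$ outside $O(1)$ points of $C_F$, by Bézout's theorem applied to the discriminant of $P$. So the corresponding bracket has absolute value at least $\varepsilon^2/4$. Lemma 5.2(b) gives
$$\mathbb E(\Phi u^{\otimes N})\gg\varepsilon^{2N}Q^{-3R}.$$
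For large $Q$ this contradicts (5.1) and (5.2). ∎

## 6. Removing the wild ramification

**Theorem 6.1.** *Let $W=\{w\ne0\}$ be a nonempty principal open subset of $\mathbb A^n_{\mathbb F_q}$, and let $\ell\ne p$. Let $V$ be a skeleton sheaf on $W$ of rank $r<\ell$ whose $V_C$ are étale sheaves. Suppose that $\mathrm{Sw}(V,Z)\le\kappa(\deg Z)$ for all closed integral curves $Z\subset W_{\overline{\mathbb F}_q}$. Then there is a dominant étale $Y\to W$ such that $V_C$ is tame for every curve $C\to Y$.*

The condition $r<\ell$ enters only through the next lemma.

**Lemma 6.2.** *Let $r<\ell$, and let $G=G^0\langle g\rangle$ be a finite subgroup of $\mathrm{GL}_r(\overline{\mathbb F}_\ell)$ with $G^0$ normal. If every element of $gG^0$ is unipotent, then $G$ is an $\ell$-group.*

*Proof.* Passing to constituents, we may assume that $G$ is irreducible. The quotient $G/G^0$ is an $\ell$-group. It permutes the isotypic components for $G^0$ transitively, so there is only one, as $r<\ell$.

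The commutant of $G^0$ is thus a matrix algebra. The element $g$ acts on it by an inner automorphism that fixes only the scalars. So the commutant consists of scalars, and $G^0$ spans all $r\times r$ matrices by Burnside's theorem.

For $h,h'\in G^0$ we have $\operatorname{tr}(gh(h'-1))=r-r=0$. Hence $h'=1$, and $G=\langle g\rangle$. ∎

*Proof of Theorem 6.1.* All fields $k$ now contain $\mathbb F_q$, and constants may depend on $W$ and $V$.

**Step 1: residual representations.** We first show, following Deligne [De2], that all $f_x$ have coefficients in one finite extension of $\mathbb Q_\ell$.

Let $x$ be a closed point of large degree $j$. Write its coordinates as polynomials of degree less than $j$ in a generator of $\mathbb F_{q^j}$. These polynomials parametrize a rational curve of degree less than $j$. The normalization $C$ of its intersection with $W$ has a point of degree $j$ above $x$. It has $O(j)$ points at infinity, and $V_C$ has total Swan conductor $O(j^2)$.

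Suppose that $\sigma\in\mathrm{Gal}(\overline{\mathbb Q}_\ell/\mathbb Q_\ell)$ fixes $f_y$ for all closed points $y$ of degree less than $j$. By (III), $V_C$ and $\sigma V_C$ have the same semisimplification, so $\sigma$ fixes $f_x$. By induction on $j$, finitely many $f_y$ generate a field containing the coefficients of all of them.

Let $\mathbb F$ be the residue field of this field, and put $\Omega=\mathrm{GL}_r(\mathbb F)$. For each curve $C\to W$, the semisimplified reduction of $V_C$ has characteristic polynomials over $\mathbb F$. It is therefore realized over $\mathbb F$ [DS, Lemme 6.13], by a homomorphism $\bar\rho_C:\pi_1(C)\to\Omega$. Its breaks are at most those of $V_C$.

Let $\Sigma_k$ be the set of $x\in W(k)$ such that $f_x$ reduces to $(1-T)^r$. On a curve, this says that $\bar\rho_C(\mathrm{Fr}_x)$ is unipotent. Thus $1_{\Sigma_k}$ is $O(1)$-Frobenian.

From now on we use only covers divisible by $T(T-w)$, unless stated otherwise. For these, $U_P\subset W_k$.

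**Step 2: the density of $\Sigma_k$ in an atom.** Let $A$ be an atom of a cover $P$ of complexity $\le M$, and let $Q$ be large in terms of $M$. We claim:

(a) Each of $A\cap\Sigma_k$ and $A\setminus\Sigma_k$ is empty or has $\gg Q^n$ elements. In particular, $|A|\gg Q^n$.

(b) $|A\cap\Sigma_k|/|A|=\alpha(A)+O(Q^{-1/2})$ for a unique fraction $\alpha(A)\in[0,1]$ with denominator at most $|\Omega|$.

For (a), let $x$ lie in one of the two sets. On each geometric line through $x$ defined over $k$, apply (2.2) to $\rho_P\times\bar\rho$. This gives $\gg Q$ points with the same Frobenius class as $x$, and they lie in the same set. There are at least $Q^{n-1}$ such lines, and they meet only at $x$.

For (b), use (2.6) and Lemma 3.1(b) to choose a $P$-good line $L$ on which the averages of $1_A$ and $1_{A\cap\Sigma_k}$ are within $O(Q^{-1/2})$ of their averages on $k^n$. Let $J\subset\Gamma_P\times\Omega$ be the image of $\pi_1(L\cap U_P)$.

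The map $J^1\to\Gamma_P^1$ is onto, and its fibres all have the same size $b\le|\Omega|$. Consider the fibres above the conjugacy class that defines $A$. They are conjugate under $J$, so each contains the same number $a$ of elements with unipotent second coordinate. By (2.2), claim (b) holds with $\alpha(A)=a/b$.

**Step 3: an atom contained in $\Sigma_k$.** Call $\alpha$ *attained* if, for some $M$, there are infinitely many $k$ with an atom $A_k$ of complexity $\le M$ and $\alpha(A_k)=\alpha$.

Some positive number is attained. Indeed, $W(k)$ is the only atom of $T(T-w)$. A fixed closed point of $W$ gives a point of $\Sigma_k$ whenever $[k:\mathbb F_q]$ is sufficiently divisible. Now apply Step 2.

Only finitely many numbers can be attained. Let $\alpha>0$ be the largest, attained by atoms $A_k$ of covers $P_k$ of complexity $\le M$. Along this sequence of fields, put
$$u_k=1_{A_k}\cdot(1_{\Sigma_k}-\alpha).$$
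These functions are $M_1$-Frobenian for a fixed $M_1$, and $\mathbb Eu_k=O(Q^{-1/2})$. Let $M'$ be attached to $M_1$ by Theorem 3.3. We show that $u_k$ is $M'$-uniform for large $Q$.

Let $P'$ be an arbitrary cover of complexity $\le M'$, and let $P''$ be the least common multiple of $P_k$ and $P'$. By the maximality of $\alpha$, every atom $A''$ of $P''$ has $\alpha(A'')\le\alpha$ once $Q$ is large, uniformly in $P'$. Each $A''$ is contained in $A_k$ or disjoint from it. So Step 2(b) gives the one-sided bound
$$\mathbb E(u_k1_{A''})\le O(Q^{-1/2}).$$
There are boundedly many of these numbers, and their sum is $\mathbb Eu_k+O(Q^{-1})=O(Q^{-1/2})$. Hence each is $O(Q^{-1/2})$ in absolute value.

Every atom of $P'$ is a union of atoms of $P''$, up to $O(Q^{n-1})$ points. So $u_k$ is $M'$-uniform for large $Q$.

By Theorem 3.3, $\|u_k\|_2\to0$. But
$$\|u_k\|_2^2=\frac{|A_k|}{Q^n}\big(\alpha(1-\alpha)+o(1)\big),\qquad |A_k|\gg Q^n.$$
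Thus $\alpha=1$. By Step 2(a), $A_k\subset\Sigma_k$ for all large $k$ in the sequence.

**Step 4: from one field to a tower.** Fix one such $k$, large in terms of $M$. Write $P=P_k$, and let $g\in\Gamma_P^1$ represent the class that defines $A_k$. Let $Y=Y_g\to U_P$ be the twisted cover of §2.3.

Let $B_j$ be the image of $Y(k_j)$ in $U_P(k_j)$. Over $k_j$ the group of $P$ is $\Gamma_P^0\langle g^j\rangle$, and the conjugacy class of $g^j$ in this group is its $\Gamma_P^0$-orbit. So by (2.4), $B_1=A_k$ and each $B_j$ is an atom of $P$ over $k_j$. We claim that
$$B_j\subset\Sigma_{k_j}\quad\text{whenever $j$ is a power of }2.\tag{6.1}$$
The complexity of $P$ does not change when the field grows. So it suffices to deduce the case $j=2$ from the case $j=1$.

Let $L$ be a $P$-good line over $k$. Its preimage $Y_L\subset Y$ is a geometrically connected curve. Let $J\subset\Gamma_P\times\Omega$ be the image of $\pi_1(L\cap U_P)$, and let $G\subset\Omega$ be the image of $\pi_1(Y_L)$. Then
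$$G^1=\{y\in\Omega:(g,y)\in J^1\}.$$
By (2.2), each such $(g,y)$ is a Frobenius element of a point of $B_1$. So $G^1$ consists of unipotent elements, and $G$ is an $\ell$-group by Lemma 6.2. Therefore $B_2\cap L(k_2)\subset\Sigma_{k_2}$.

Fix $\theta\in k_2\setminus k$. Every point of $k_2^n$ is $a+\theta b$ for a unique line $(a,b)$ over $k$. So by Lemma 3.1(b), $B_2\setminus\Sigma_{k_2}$ has $O(Q^{2n-1})$ elements. By Step 2(a) over $k_2$, it is empty or has $\gg Q^{2n}$ elements. Hence it is empty, which proves (6.1).

**Step 5: all points of $Y$.** Let $y$ be a closed point of $Y$, and choose $y_0\in Y(k)$. By (II), both lift, with the same residue fields, to a smooth connected curve $C\to Y$. This curve is geometrically connected over $k$, since it has a $k$-point.

Let $G\subset\Omega$ be the image of $\bar\rho_C$, and let $h\in G^1$ be the image of Frobenius at the lift of $y_0$. Then $h$ is unipotent. Take $j$ to be a power of $2$ that is large in terms of $C$. By (2.2) and (6.1), every element of $h^jG^0$ is unipotent. By Lemma 6.2, $G^0$ is an $\ell$-group, and hence so is $G=G^0\langle h\rangle$. Thus $f_y$ reduces to $(1-T)^r$.

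This holds for every closed point of $Y$. By Čebotarev's theorem, $\bar\rho_C$ has $\ell$-group image for every curve $C\to Y$. So $V_C$ has pro-$\ell$ monodromy, and is tame. ∎

## 7. Proofs of Theorems A and B

**Lemma 7.1.** *Ramification bounded by a divisor $D$ implies condition (2) of Theorem B.*

*Proof.* Let $U\subset\mathbb A^m$ be the given embedding, and let $\widetilde X$ be the closure of $U$ in $\overline X\times\mathbb P^m$. The pullback $H$ of the hyperplane at infinity is an effective Cartier divisor with support exactly $\widetilde X\setminus U$. The pullback of $D$ is supported in this set, so it is at most $cH$ for some $c$. Restricting to the completed normalization of $Z$ gives $\mathrm{Sw}(V,Z)\le c\deg Z$. ∎

### Changing the prime

By (IV) for curves, a field isomorphism $\sigma:\overline{\mathbb Q}_\ell\to\overline{\mathbb Q}_{\ell'}$ turns $V$ into a skeleton sheaf $\sigma V$.

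Let $C$ be the normalization of $Z$ over a finite field of definition. The Grothendieck–Ogg–Shafarevich formula, or the Christol–Mebkhout index formula if $\ell=p$, gives
$$\mathrm{Sw}(V,Z)=r\chi_c(C)-\chi_c(C,V_C).\tag{7.1}$$
Here $-\chi_c(C,V_C)$ is the degree of the rational function $L(C,V_C,T)$, which is determined by the $f_x$. Hence $\mathrm{Sw}(\sigma V,Z)=\mathrm{Sw}(V,Z)$.

By (IV) on $X$, condition (1) is also unchanged by $\sigma$. So in proving Theorem B we may choose the prime $\ell\ne p$ freely.

### Proof of Theorem B

A lisse Weil sheaf has ramification bounded by some divisor [EK, Proposition 3.9]. So Lemma 7.1 gives (1)⇒(2). The implication (2)⇒(3) is trivial.

Assume (3). We may take $\kappa$ nondecreasing, with $\kappa(\delta)\ge\delta$.

*A projection to affine space.* Write $\mathbb F_q(X)=\mathbb F_q(x_1,\dots,x_n)(\theta)$, where $\theta$ is separable and integral over $\mathbb F_q[x]$. Let $P_0$ be its minimal polynomial, of degree $d$. For a suitable nonzero multiple $w$ of $\Delta_{P_0}$, the scheme $U'=\{P_0=0,\ w\ne0\}$ is an open subset of $U$. The projection $\pi:U'\to W=\{w\ne0\}$ is finite étale of degree $d$. Choose $\ell\ne p$ with $\ell>rd$.

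*Reduction to étale sheaves.* For $x\in X(k)$, factor $f_x$ according to the numbers $v_\ell(\lambda)/[k:\mathbb F_q]$, where $\lambda$ runs over its reciprocal roots. An irreducible Weil sheaf on a curve is a constant twist of an étale sheaf, and it is étale when its Frobenius eigenvalues are units [EK, Propositions 4.2 and 4.3]. So on every curve, this factorization comes from a decomposition of the semisimplification of $V_C$.

By (II), the degrees of the factors do not depend on $x$. Thus $V$ is a direct sum of constant twists of skeleton sheaves that are étale on all curves. Each summand satisfies (3). We may therefore assume that all $V_C$ are étale.

*Pushing forward.* For a curve $C\to W$, let $V'_C$ be the direct image of $V$ along $C\times_WU'\to C$. Its Frobenius polynomial at a point depends only on the image of that point in $W$. So this defines a skeleton sheaf $V'$ on $W$, of rank $rd<\ell$.

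Let $Z\subset W_{\overline{\mathbb F}_q}$ be a closed integral curve. Let $Z_1,\dots,Z_m$, with $m\le d$, be the closures in $U_{\overline{\mathbb F}_q}$ of the components of $\pi^{-1}Z$. By (7.1),
$$\mathrm{Sw}(V',Z)=\sum_i\mathrm{Sw}(V,Z_i)+r\,\mathrm{Sw}(\pi_*\overline{\mathbb Q}_\ell,Z).$$
The last term is $O(\deg Z)$ by Lemma 3.1(a).

The coordinates of $U$ are fixed polynomials in $x_1,\dots,x_n,\theta,1/w$. Each of these functions has $O(\deg Z)$ poles on $Z_i$, counted with multiplicity. So $\deg Z_i\le c\deg Z$ for a constant $c$. Hence
$$\mathrm{Sw}(V',Z)\le d\,\kappa(c\deg Z)+O(\deg Z),$$
and the right side is again $o((\deg Z)^{n/(n-1)})$.

*Conclusion.* Theorem 6.1 gives a dominant étale $Y\to W$ that makes $V'$ tame on all curves. Put $X'=Y\times_WU'$, which is dominant and étale over $X$.

For a curve $C\to X'$, the cover $C\times_WU'\to C$ has a section. So $V_C$ is a direct summand of $V'_C$, up to semisimplification, and is tame. By (I), $V$ comes from a lisse sheaf on $X$. ∎

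### Proof of Theorem A

If $\dim X\le1$ there is nothing to prove. Otherwise, combine Lemma 7.1 with Theorem B. The resulting object has ramification bounded by $D$, since that condition is defined on curves. Injectivity of $\mathcal R_r(X,D)\to\mathcal V_r(X,D)$ is Čebotarev's theorem [EK, Proposition 4.1]. ∎
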